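\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\fc}{{\mathfrak c}}
\DeclareMathOperator{\dist}{dist}

\begin{document}


\title[Epimorphisms from $C^*$-algebras]{Automatic continuity of epimorphisms from $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every homomorphism from a $C^*$-algebra onto a Banach algebra is continuous.
This answers a question left open by Esterle's solution of the commutative case in 1980.
More precisely, a homomorphism from a $C^*$-algebra into a Banach algebra either is continuous and has closed range, or has a range of codimension at least $2^{\aleph_0}$ in its closure.
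No set-theoretic hypothesis is needed.
Examples show that the result does not extend to uniform algebras and that, under the continuum hypothesis, the bound $2^{\aleph_0}$ is attained.
\end{abstract}

\maketitle

\section{Introduction and statement of main result}\label{S:intro}

The basic fact about the continuity of surjective homomorphisms is due to Johnson.

\begin{theorem}[\cite{Jo67}, see also {\cite[\S5.1]{Da00}}]\label{T:Johnson}
Let $A$ and $B$ be complex Banach algebras, with $B$ semisimple.
Then every surjective homomorphism $\theta:A\to B$ is continuous.
\end{theorem}

For general $A$, some restriction on $B$ is necessary.
A long-standing problem asks whether none is needed when $A$ is a $C^*$-algebra:
\emph{is every homomorphism from a $C^*$-algebra onto a Banach algebra continuous?}
Accounts of the problem can be found in \cite[\S5.4]{Da00} and \cite{Ru93}.
Surjectivity matters here. Assuming the continuum hypothesis, Dales \cite{Da79} and Esterle \cite{Es78} constructed discontinuous homomorphisms from $C[0,1]$ into Banach algebras.

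Esterle \cite{Es80} showed that the answer is yes if $A$ is commutative, and Laursen \cite{La87} showed that it is yes if $B$ is commutative.
Runde \cite{Ru93} proved that $\theta$ is always continuous on the centre of $A$.
As far as we know, the general case has remained open.
We settle it here, in a stronger form. Throughout, $\fc:=2^{\aleph_0}$.

\begin{theorem}\label{T:main}
Let $A$ be a $C^*$-algebra, let $B$ be a complex Banach algebra, and let $\theta:A\to B$ be a homomorphism.
Then these three conditions are equivalent:
\begin{enumerate}[\normalfont\rm(i)]
\item $\theta$ is continuous.
\item $\theta(A)$ is closed in $B$.
\item $\theta(A)$ has codimension less than $\fc$ in its closure.
\end{enumerate}
In particular, if $\theta$ is surjective, then it is continuous.
\end{theorem}

Two steps of our proof resemble the argument by which Chu, Hartz, Mashreghi and Ransford \cite[\S3]{CHMR} proved that multiplicative functionals on complete Pick spaces are continuous.
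Using a theorem of Jury and Martin \cite{JM19}, they factor a whole sequence through one element, $f_n=h_ng$.
The possibly discontinuous map is then applied to $g$ just once, where it contributes a constant, and the dependence on $n$ is controlled inside a Banach algebra.
Earlier forms of this device go back to Bade and Curtis \cite{BC60} and Varopoulos \cite{Va64}.
We use it directly in two places.

The overall plan is Esterle's \cite{Es80}. In the commutative case, he compares elements by divisibility modulo a prime ideal, and shows that such a comparison is incompatible with completeness.
In the non-commutative case we can still compare suitable positive elements by size.
However, an inequality $c\le d$ only makes $c$ divisible by a fractional power of $d$, and we have no control over fractional powers modulo a non-closed ideal.
We therefore replace division by Sylvester's equation
\[
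dx+xc^4=c^3,
\]
in which no roots occur. A single solution $x$ serves as a common factor, on the left and on the right, for all the high powers of $c$. This produces norm estimates to which Baire's theorem can be applied.

We collect standard material in \S\ref{S:background}, study kernels in \S\ref{S:kernels} and Sylvester's equation in \S\ref{S:Sylvester}, and prove Theorem~\ref{T:main} in \S\ref{S:proof}.
The hypotheses are tested against two examples in \S\ref{S:examples}, and \S\ref{S:quotients} draws some consequences for quotient algebras.


\section{Background on $C^*$-algebras}\label{S:background}

This section fixes notation and states the results that we quote. General references are the books of Pedersen \cite{Pe79} and Dales \cite{Da00}.

\subsection{Conventions}
All algebras are complex, and none is assumed to be unital or separable. The symbol $1$ denotes an adjoined identity.
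Homomorphisms are linear and multiplicative, and need not respect any involution.
Ideals are two-sided, and need not be closed.

An element $\beta$ of a Banach algebra is \emph{quasinilpotent} if its spectral radius is zero, that is, if $\|\beta^n\|^{1/n}\to0$.
A homomorphism between Banach algebras, continuous or not, does not increase spectral radii.
Dimension and codimension are meant in the algebraic sense. A Banach space of dimension less than $\fc$ is finite-dimensional \cite{La73}.

\subsection{Positive elements}
Let $A$ be a $C^*$-algebra, with positive cone $A_+$. For $a\in A_+$, we write
\[
C^*(a):=\{f(a): f\in C[0,\infty),\ f(0)=0\}.
\]
The set $\overline{aAa}$ is a $C^*$-subalgebra of $A$ containing $C^*(a)$. If $b$ is one of its positive elements, then $\overline{bAb}\subset\overline{aAa}$.
Each self-adjoint $h\in A$ decomposes as $h=h_+-h_-$, where $h_\pm\ge0$ and $h_+h_-=0$. Both parts lie in every $C^*$-subalgebra that contains $h$.
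If $J$ is a closed ideal of $A$, then $J$ and $A/J$ are $C^*$-algebras.

\subsection{Common factors}
We need the following case of \cite[Proposition~1.4.5]{Pe79}.

\begin{proposition}\label{P:Pedersen}
Let $A$ be a $C^*$-algebra, and let $x,a\in A$ satisfy $xx^*\le a$.
Then $x=a^{1/4}u$ for some $u\in A$ with $\|u\|\le\|a\|^{1/4}$.
\end{proposition}

It yields a well-known $C^*$-counterpart of the Jury--Martin theorem.

\begin{proposition}\label{P:common}
Let $(f_n)$ be a sequence in a $C^*$-algebra $A$ with $\sum_n\|f_n\|^2<\infty$.
Then there are $g\in A$ and a bounded sequence $(h_n)$ in $A$ such that $f_n=gh_n$ for every $n$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{P:Pedersen} to each $f_n$ with $a:=\sum_kf_kf_k^*$, and take $g:=a^{1/4}$.
\end{proof}

\subsection{Minimality of the norm}
The last result that we quote is due to Cleveland. It makes no continuity assumption.

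\begin{theorem}[\cite{Cl63}]\label{T:Cleveland}
Let $\theta$ be an injective homomorphism from a $C^*$-algebra $A$ into a Banach algebra.
Then there is a constant $C$ such that $\|x\|\le C\|\theta(x)\|$ for all $x\in A$.
\end{theorem}


\section{Kernels of homomorphisms}\label{S:kernels}

In this section, $\theta$ is an arbitrary homomorphism from a $C^*$-algebra $A$ into a Banach algebra $B$, and
\[
I:=\ker\theta,\qquad J:=\overline{I}.
\]
Our aim is the following comparison principle.

\begin{theorem}\label{T:compare}
If $I\ne J$, then there exists $b\in J_+\setminus I$ such that every self-adjoint $h\in\overline{bAb}$ satisfies $h_+\in I$ or $h_-\in I$.
\end{theorem}

The ingredients are essentially known. They are forms of the main boundedness theorem of Bade and Curtis \cite{BC60}, and of the stability lemma of Sinclair \cite{Si75} and Jewell--Sinclair \cite{JS76}.
The versions that we need have short proofs, so we include them.

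\begin{lemma}\label{L:small}
Let $a\in J_+$ and $c\in C^*(a)$. For each $\epsilon>0$, there exists $c'\in C^*(a)$ with $\|c'\|<\epsilon$ and $\theta(c')=\theta(c)$.
Consequently $\theta(c)$ is quasinilpotent.
\end{lemma}

\begin{proof}
Let $f\in C[0,\infty)$ vanish near $0$. Choose $g\in C[0,\infty)$ with $g(0)=0$ and $fg=f$.
As $g(a)\in J$, there exists $v\in I$ with $\|g(a)-v\|<1$.
Then $1-g(a)+v$ is invertible, and
\[
f(a)\bigl(1-g(a)+v\bigr)=f(a)v\in I,
\]
so $f(a)\in I$. Such elements $f(a)$ are dense in $C^*(a)$, which gives the first assertion.
The spectral radius of $\theta(c)=\theta(c')$ is at most $\|c'\|<\epsilon$, which gives the second.
\end{proof}

\begin{lemma}\label{L:stable}
Let $a\in J_+$. Then the space $Y:=\overline{\theta(a^tC^*(a))}$ is the same for all $t>0$.
It is a closed commutative subalgebra of $B$, it contains $\theta(a^t)$ for all $t>0$, and $\theta(a)^kY$ is dense in $Y$ for all integers $k\ge1$.
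\end{lemma}

\begin{proof}
We may assume that $\|a\|\le1$. Put $Y_t:=\overline{\theta(a^tC^*(a))}$. These spaces decrease as $t$ increases, and
\begin{equation}\label{E:shift}
Y_{s+t}=\overline{\theta(a^s)Y_t}\qquad(s,t>0).
\end{equation}

Fix $\tau>0$ and numbers $0<t_1<t_2<\dots<\tau$. Suppose that $Y_{t_n}\ne Y_{t_{n+1}}$ for every $n$.
Then we can successively choose $c_n\in C^*(a)$ such that
\[
\dist\bigl(\theta(a^{t_n}c_n),Y_{t_{n+1}}\bigr)>n+\Bigl\|\sum_{k<n}\theta(a^{t_k}c_k)\Bigr\|.
\]
By Lemma~\ref{L:small}, we can also arrange that $\|c_n\|<2^{-n}$. Let $x:=\sum_ka^{t_k}c_k$.
The tail $\sum_{k>n}a^{t_k}c_k$ belongs to $a^{t_{n+1}}C^*(a)$, so its image lies in $Y_{t_{n+1}}$. Hence
\[
\|\theta(x)\|\ge\dist\bigl(\theta(x),Y_{t_{n+1}}\bigr)>n
\]
for every $n$, which is absurd.

Thus $Y_u=Y_{u+\delta}$ for some $u\in(0,\tau)$ and $\delta>0$.
By \eqref{E:shift}, we get $Y_u=Y_{u+k\delta}$ for all $k\ge1$, and so $Y_t=Y_u$ for all $t\ge u$.
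As $\tau$ was arbitrary, $Y_t$ does not depend on $t$.
The remaining assertions follow from \eqref{E:shift} and the fact that $a^t\in a^{t/2}C^*(a)$.
\end{proof}

\begin{lemma}\label{L:ideal}
The ideal $I$ has the following properties.
\begin{enumerate}[\normalfont\rm(a)]
\item If $a\in J_+$ and $a^s\in I$ for some $s>0$, then $a^t\in I$ for all $t>0$.
\item If $0\le a\le v$ and $v\in I$, then $a\in I$.
\item If $x\in I$, then $x^*\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The space $Y$ of Lemma~\ref{L:stable} is zero, and it contains every $\theta(a^t)$.

(b) By Proposition~\ref{P:Pedersen}, $a^{1/2}\in v^{1/4}A$, and $v^{1/4}\in I$ by (a).

(c) By Proposition~\ref{P:Pedersen}, $x^*\in(x^*x)^{1/4}A$, and $(x^*x)^{1/4}\in I$ by (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:compare}]
Since $J_+$ spans $J$, there exists $b_0\in J_+\setminus I$.
If the theorem is false, then we can successively choose self-adjoint elements $h_n\in\overline{b_{n-1}Ab_{n-1}}$ such that neither $a_n:=(h_n)_+$ nor $b_n:=(h_n)_-$ belongs to $I$.
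All these elements lie in $J$.
We have $a_nb_n=0$, and $a_m\in\overline{b_nAb_n}$ for $m>n$. Therefore $a_na_m=0$ whenever $m\ne n$.

By Lemma~\ref{L:ideal}(a), $\theta(a_n)^2\ne0$, so there are scalars $\lambda_n>0$ with
\[
\lambda_n\|\theta(a_n)^2\|>n\|\theta(a_n)\|.
\]
Lemma~\ref{L:small} provides $c_n\in C^*(a_n)$ with $\|c_n\|<2^{-n}$ and $\theta(c_n)=\lambda_n\theta(a_n)$.
The element $g:=\sum_nc_n$ is a common factor of the products $a_nc_n$, because $a_nc_n=a_ng$. Hence
\[
n\|\theta(a_n)\|<\|\theta(a_nc_n)\|\le\|\theta(a_n)\|\,\|\theta(g)\|.
\]
This gives $\|\theta(g)\|>n$ for every $n$, a contradiction.
\end{proof}


\section{Sylvester's equation}\label{S:Sylvester}

This section contains two opposing results.
In a $C^*$-algebra, the equation $dx+xc^4=c^3$ has a solution whenever $d$ dominates $c$.
In a Banach algebra, an equation of this type has no solution, even approximately, if $c$ is quasinilpotent but not nilpotent and $d$ is a sufficiently small multiple of a power of $c$.

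The first result uses the integral formula of Heinz, for which see \cite{BR97}.
The usual hypothesis of disjoint spectra is not available, and the inequality $c\le d$ takes its place.

\begin{proposition}\label{P:solve}
Let $A$ be a $C^*$-algebra, and let $c,d\in A$ satisfy $0\le c\le d$.
Then there exists $x\in A$ such that $dx+xc^4=c^3$.
\end{proposition}

\begin{proof}
Define $F:[0,\infty)\to A$ by $F(t):=\exp(-td)\,c^3\exp(-tc^4)$. For $t>0$, we have
\[
\|\exp(-td)c^{1/2}\|^2=\|\exp(-td)\,c\,\exp(-td)\|\le\|d\exp(-2td)\|\le t^{-1}
\]
and
\[
\|c^{5/2}\exp(-tc^4)\|\le t^{-5/8}\sup_{s\ge0}s^{5/8}\exp(-s)\le t^{-5/8}.
\]
Hence $\|F(t)\|\le t^{-9/8}$, and the integral $x:=\int_0^\infty F(t)\,dt$ converges in $A$.
Integrating the identity $-F'(t)=dF(t)+F(t)c^4$ over $[0,\infty)$ gives $c^3=dx+xc^4$.
\end{proof}

The second result rests on
formula \eqref{E:iterate} below, in which one element $e$ serves for all $n$.

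\begin{proposition}\label{P:nosolve}
Let $\beta$ be a quasinilpotent element of a Banach algebra $B$, and let $p,N$ be integers with $1\le p<N$.
Suppose that $(r_k)$ and $(e_k)$ are bounded sequences in $B$ such that $r_k\beta=\beta r_k$ for all $k$ and
\[
\beta^{N+1}r_ke_k+e_k\beta^N\to\beta^p\qquad(k\to\infty).
\]
Then $\beta$ is nilpotent.
\end{proposition}

\begin{proof}
We work in the Banach algebra $\ell^\infty(B)/c_0(B)$, which contains $B$ isometrically as the constant sequences.
Let $r$ and $e$ be the classes of $(r_k)$ and $(e_k)$, and put $q:=\beta r$.
Then $r$ commutes with $\beta$, so $q$ is quasinilpotent. The hypothesis becomes
\[
e\beta^N=\beta^p-q\beta^Ne.
\]
Multiplying repeatedly by $\beta^N$ on the right, and substituting for $e\beta^N$ each time, we find by induction that
\begin{equation}\label{E:iterate}
s_n\,\beta^{p+N(n-1)}=e\beta^{Nn}-(-q)^n\beta^{Nn}e\qquad(n\ge1),
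\end{equation}
where $s_n:=\sum_{j=0}^{n-1}(-q)^j$.

Put $\delta:=N-p\ge1$. Given an integer $t\ge N^2$, write $t=Nn+i$ with $0\le i<N$, and note that $n>i$.
Multiplying \eqref{E:iterate} by $\beta^i$ on the right, we obtain
\[
s_n\,\beta^{t-\delta}=e\beta^{t}-(-1)^n\beta^{t}\,(\beta^{n-i}r^n)\,e\beta^i .
\]
As $n\to\infty$, we have $\|\beta^{n-i}\|\,\|r\|^n\to0$ for each of the finitely many values of $i$, since $\beta$ is quasinilpotent.
Also $s_n\to(1+q)^{-1}$, so for large $n$ the elements $s_n$ are invertible, with uniformly bounded inverses.
Hence there are constants $C$ and $t_0$ such that
\[
\|\beta^{t-\delta}\|\le C\|\beta^t\|\qquad(t\ge t_0).
\]
It follows that $\|\beta^{t_0}\|\le C^j\|\beta^{t_0+j\delta}\|$ for all $j\ge1$.
The right-hand side tends to zero as $j\to\infty$, so $\beta^{t_0}=0$.
\end{proof}


\section{Proof of Theorem~\ref{T:main}}\label{S:proof}

Most of the work goes into showing that the kernel is closed.

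\begin{theorem}\label{T:kernel}
Let $\theta$ be a homomorphism from a $C^*$-algebra $A$ into a Banach algebra $B$.
If $\ker\theta$ is not closed, then $\theta(A)$ has codimension at least $\fc$ in its closure.
\end{theorem}

\begin{proof}
We keep the notation $I,J$ of \S\ref{S:kernels}.
Let $b$ be the element given by Theorem~\ref{T:compare}. Scaling $b$ does not change $\overline{bAb}$, so we may assume that $\|b\|\le1/8$.
Put $\beta:=\theta(b)$. It is quasinilpotent by Lemma~\ref{L:small}, and it is not nilpotent by Lemma~\ref{L:ideal}(a).
Let $Y$ be the space associated with $b$ in Lemma~\ref{L:stable}.
Thus $Y$ is a commutative Banach algebra with $\beta\in Y\subset\overline{\theta(A)}$.

For integers $\ell,m\ge1$, let $G_{\ell,m}$ be the set of those $y\in Y$ for which there exist $r,e\in B$ satisfying
\begin{equation}\label{E:G}
\|r\|\le m,\qquad\|e\|\le m,\qquad r\beta=\beta r,\qquad yre+e\beta^{4\ell}=\beta^{3\ell}.
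\end{equation}
Let $G$ be the union of all the sets $G_{\ell,m}$.

\medskip
\emph{Step 1: $G$ is meagre in $Y$.}
Suppose that the closure of some $G_{\ell,m}$ has non-empty interior in $Y$.
By Lemma~\ref{L:stable}, this closure contains a point $\beta^{4\ell+1}z$ with $z\in Y$.
Choose $y_k\in G_{\ell,m}$ converging to that point, and let $r_k,e_k$ correspond to $y_k$ as in \eqref{E:G}. Then
\[
\beta^{4\ell+1}(zr_k)e_k+e_k\beta^{4\ell}-\beta^{3\ell}=(\beta^{4\ell+1}z-y_k)r_ke_k\to0.
\]
The sequences $(zr_k)$ and $(e_k)$ are bounded, and each $zr_k$ commutes with $\beta$.
Proposition~\ref{P:nosolve} now says that $\beta$ is nilpotent, which is false.
So each $G_{\ell,m}$ is nowhere dense.

\medskip
\emph{Step 2: if $y\in Y$ and $\beta^ky\in\theta(A)$ for some integer $k\ge1$, then $y\in G$ or $y+\beta\in G$.}
Choose $w\in A$ with $\theta(w)=\beta^ky$, and define
\[
y_0:=y,\qquad y_1:=y+\beta,\qquad u_0:=bwb,\qquad u_1:=bwb+b^{k+3}.
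\]
For $j=0,1$, we have $u_j\in\overline{bAb}$ and $\theta(u_j)=\beta^{k+2}y_j$.
Put $\ell:=2k+7$, and consider the self-adjoint elements
\[
h_j:=b^\ell-u_ju_j^*\in\overline{bAb}.
\]
Since $u_ju_j^*\le b^\ell+(h_j)_-$, we have
\begin{align*}
b^{\ell-1}=(u_1-u_0)(u_1-u_0)^*
&\le2u_0u_0^*+2u_1u_1^*\\
&\le4b^\ell+2(h_0)_-+2(h_1)_-.
\end{align*}
Also $4b^\ell\le\frac12b^{\ell-1}$, because $\|b\|\le1/8$. Therefore
\[
b^{\ell-1}\le4(h_0)_-+4(h_1)_-.
\]
As $b^{\ell-1}\notin I$, Lemma~\ref{L:ideal}(b) shows that $(h_j)_-\notin I$ for at least one $j$.
Fix such a $j$. By the choice of $b$, we must have $(h_j)_+\in I$.

Now define
\[
d:=u_ju_j^*+(h_j)_+=b^\ell+(h_j)_-.
\]
The second expression shows that $d\ge b^\ell$. By Proposition~\ref{P:solve}, there exists $x\in A$ with
\begin{equation}\label{E:upstairs}
dx+xb^{4\ell}=b^{3\ell}.
\end{equation}
The first expression shows that
\[
\theta(d)=\theta(u_j)\theta(u_j^*)=y_jr,\qquad\text{where }r:=\beta^{k+2}\theta(u_j^*).
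\]
Since $\theta(u_j)\in Y$, it commutes with $\beta$, which means that $u_jb-bu_j\in I$.
By Lemma~\ref{L:ideal}(c), we also have $bu_j^*-u_j^*b\in I$. Hence $r$ commutes with $\beta$.
Applying $\theta$ to \eqref{E:upstairs}, we obtain \eqref{E:G} for $y_j$, with $e:=\theta(x)$ and $m$ large enough.
Thus $y_j\in G$.

\medskip
\emph{Step 3: conclusion.}
By Step~1 and Baire's theorem, there exists $y\in Y$ lying in neither $G$ nor $G-\beta$. By Step~2,
\begin{equation}\label{E:outside}
\beta^ky\notin\theta(A)\qquad(k\ge1).
\end{equation}
This already shows that $\theta(A)$ is not closed.
To finish, we check that the elements $\theta(b^t)y$ $(t>0)$, all of which belong to $Y$, are linearly independent modulo $\theta(A)$.

A non-trivial relation between them, divided by the coefficient of the smallest exponent $t$ that occurs, takes the form
\[
\theta\bigl(b^t(1+c)\bigr)y=\theta(v),\qquad\text{where }c\in C^*(b)\text{ and }v\in A.
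\]
By Lemma~\ref{L:small}, we may assume that $\|c\|<1$.
Take an integer $k>t$, and put $a:=b^{k-t}(1+c)^{-1}\in C^*(b)$.
Multiplying the relation by $\theta(a)$ on the left gives $\beta^ky=\theta(av)$, contrary to \eqref{E:outside}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that (i) holds. Then $A/\ker\theta$ is a $C^*$-algebra, and the induced map $A/\ker\theta\to B$ is continuous.
It is also bounded below, by Theorem~\ref{T:Cleveland}, so its range is closed. Thus (i)$\Rightarrow$(ii).
The implication (ii)$\Rightarrow$(iii) is trivial.

Suppose now that (iii) holds. By Theorem~\ref{T:kernel}, $\ker\theta$ is closed.
Replacing $A$ by $A/\ker\theta$ and $B$ by $\overline{\theta(A)}$, we may assume that $\theta$ is injective and has dense range.
By Theorem~\ref{T:Cleveland}, the map $\theta^{-1}:\theta(A)\to A$ is bounded, so it extends to a continuous homomorphism $\pi:B\to A$ with $\pi(\theta(x))=x$ for all $x\in A$.
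Put $S:=\ker\pi$. This is a closed ideal of $B$, and $B=\theta(A)\oplus S$.
By (iii), $S$ has dimension less than $\fc$, and so it is finite-dimensional.
(If $\theta$ is surjective, then $S=0$, and the open mapping theorem already shows that $\theta=\pi^{-1}$ is continuous.)

Consider the ideal
\[
K:=\{g\in A:\theta(g)S=0\}.
\]
It is the kernel of a homomorphism from $A$ into the finite-dimensional algebra of linear operators on $S$.
Hence it has finite codimension, and it is closed by Theorem~\ref{T:kernel}.
It therefore suffices to prove that $\theta$ is continuous on $K$.

By the open mapping theorem, there is a constant $C$ such that each $h\in A$ equals $\pi(y)$ for some $y\in B$ with $\|y\|\le C\|h\|$.
In that case $\theta(h)-y\in S$, so $\theta(gh)=\theta(g)y$ for all $g\in K$. Consequently
\begin{equation}\label{E:onefactor}
\|\theta(gh)\|\le C\|\theta(g)\|\,\|h\|\qquad(g\in K,\ h\in A).
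\end{equation}

We can now conclude as in \cite[\S3]{CHMR}.
If $\theta$ were unbounded on $K$, then we could find $f_n\in K$ with $\sum_n\|f_n\|^2<\infty$ and $\|\theta(f_n)\|\to\infty$.
Proposition~\ref{P:common}, applied in the $C^*$-algebra $K$, gives $f_n=gh_n$, with $g\in K$ fixed and $(h_n)$ bounded.
By \eqref{E:onefactor}, the sequence $(\theta(f_n))$ is then bounded, a contradiction.
Thus (iii)$\Rightarrow$(i).
\end{proof}


\section{Two examples on the hypotheses}\label{S:examples}

Both examples below come from known constructions.
The first, a discontinuous point derivation, shows that Theorem~\ref{T:main} does not pass to closed subalgebras of $C^*$-algebras, even commutative ones.

\begin{proposition}\label{P:uniform}
There is a discontinuous homomorphism from a uniform algebra onto a two-dimensional Banach algebra.
\end{proposition}

\begin{proof}
Let $A$ be the algebra of bounded holomorphic functions on the open unit ball of $\ell^2$, with the supremum norm.
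Choose a discontinuous linear functional $\phi$ on the dual space $(\ell^2)^*$, and set
\[
\theta(h):=\begin{pmatrix}h(0)&\phi(h'(0))\\0&h(0)\end{pmatrix}\qquad(h\in A).
\]
By the product rule, $\theta$ is a homomorphism. Its range is two-dimensional.
The algebra $A$ contains $(\ell^2)^*$ isometrically, and on this subspace the upper right entry of $\theta$ is $\phi$. Hence $\theta$ is discontinuous.
\end{proof}

\begin{remark}
The same formula works on the multiplier algebra of the Drury--Arveson space in infinitely many variables, which also contains $(\ell^2)^*$ isometrically.
So Theorem~\ref{T:main} has no direct analogue for the multiplier algebras considered in \cite{CHMR}.
\end{remark}

The second example concerns the cardinal in condition (iii). It also shows that a homomorphism from a $C^*$-algebra onto an incomplete normed algebra need not be continuous.

\begin{proposition}\label{P:CH}
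Assume the continuum hypothesis. Then there is a discontinuous homomorphism from $C[0,1]$ into a Banach algebra whose range has codimension exactly $\fc$ in its closure.
\end{proposition}

\begin{proof}
Take any of the discontinuous homomorphisms of \cite{Da79,Es78}.
Its range has cardinality $\fc$, so the closure of the range has cardinality at most $\fc^{\aleph_0}=\fc$.
The codimension is therefore at most $\fc$, and it is at least $\fc$ by Theorem~\ref{T:main}.
\end{proof}

Some extra axiom is needed in Proposition~\ref{P:CH}.
By a theorem of Solovay and Woodin, it is relatively consistent with ZFC that all homomorphisms from $C[0,1]$ into Banach algebras are continuous; see \cite{DW87}.
Theorem~\ref{T:main}, by contrast, is a theorem of ZFC.


\section{Quotient algebras}\label{S:quotients}

Theorem~\ref{T:main} implies that the closed ideals of a $C^*$-algebra can be recognized from their quotients alone.

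\begin{corollary}\label{C:ideals}
Let $I$ be an ideal of a $C^*$-algebra $A$.
Then $A/I$ admits a Banach-algebra norm if and only if $I$ is closed. In that case, every such norm is equivalent to the quotient norm.
If $I$ is not closed, then, for every algebra norm on $A/I$, the algebra $A/I$ has codimension at least $\fc$ in its completion.
\end{corollary}

\begin{proof}
If $I$ is closed, then the quotient norm is complete.
Conversely, if $A/I$ is given a Banach-algebra norm, then the quotient map is continuous by Theorem~\ref{T:main}.
Hence $I$ is closed, and the two norms are equivalent by the open mapping theorem.
For the last assertion, apply Theorem~\ref{T:kernel} to the map from $A$ into the completion of $A/I$.
\end{proof}

In particular, when the domain is a $C^*$-algebra, the hypothesis of semisimplicity in Theorem~\ref{T:Johnson} holds automatically.

\begin{corollary}\label{C:images}
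A Banach algebra that is a homomorphic image of a $C^*$-algebra is topologically isomorphic to a $C^*$-algebra, and hence is semisimple.
In particular, no non-zero radical Banach algebra is such an image.
\end{corollary}

\begin{proof}
Apply Corollary~\ref{C:ideals} to the kernel of the homomorphism.
\end{proof}

\end{document}
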